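# Periodic homogenization on rough domains: the exact rate of convergence and the first-order term

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $-\operatorname{div}A(x/\varepsilon)\nabla$ with bounded measurable periodic coefficients. For the scalar symmetric Dirichlet problem on an arbitrary bounded open set, we determine the worst-case $L^2$ operator error up to constants. On Lipschitz domains we prove the sharp $O(\varepsilon)$ estimate for symmetric systems with Dirichlet or Neumann conditions, removing the logarithm of Kenig, Lin and Shen. We then identify the term of order $\varepsilon$, for solutions and for eigenvalues, on every Lipschitz domain. The same argument homogenizes oscillating Dirichlet data without smoothness, curvature or Diophantine assumptions on the boundary.

## 1. Introduction

Let $d\ge2$, $m\ge1$, $\mathbb M=\mathbb R^{m\times d}$ and $0<\varepsilon\le1$. Let $A:\mathbb T^d\to\mathcal L(\mathbb M)$ be measurable, with $|A|\le\Lambda$ and $A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2$. For a periodic function $\beta$, write $\beta^\varepsilon(x)=\beta(x/\varepsilon)$ and let $\langle\beta\rangle$ be its mean. We write $(f,g)=\int f\cdot g$ and sum over repeated indices.

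For $\xi\in\mathbb M$, the corrector $\chi\xi\in H^1(\mathbb T^d;\mathbb R^m)$ is the mean-zero solution of $\operatorname{div}(AT\xi)=0$, where $T\xi=\xi+\nabla(\chi\xi)$. Put
$$\hat A=\langle AT\rangle,\qquad L_\varepsilon=-\operatorname{div}A^\varepsilon\nabla,\qquad L_0=-\operatorname{div}\hat A\nabla .$$

### 1.1 Previous results

**Rates.** Griso [12] proved that on $C^{1,1}$ domains the $L^2$ error and the interior $H^1$ error are $O(\varepsilon)$. Suslina [23] proved the $L^2$ estimate for systems. Griso also sought estimates under minimal hypotheses on the boundary, but on nonconvex polygons he obtained only $\varepsilon^s$ with $s<1$.

On Lipschitz domains, Kenig, Lin and Shen [13] obtained $\varepsilon|\log\varepsilon|^{1/2+}$ for symmetric Hölder coefficients. Xu [24] obtained $\varepsilon|\log\varepsilon|$ for measurable coefficients. Shen [20] obtained $O(\varepsilon)$ when the homogenized solution is in $H^2$, which generally fails on such domains. The optimal rate is recorded as an open problem in [26].

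Senik [19] treats much more general operators on weakly Lipschitz domains. He bounds the error by the first power of a modulus of continuity of the homogenized gradient.

**The term of order $\varepsilon$.** Identifying this term is the boundary layer problem of Bensoussan, Lions and Papanicolaou [5]. Polygons with rational normals were treated in [17, 16]; there the answer depends on the sequence $\varepsilon\to0$. Gérard-Varet and Masmoudi [11] treated convex polygons with Diophantine normals and smooth uniformly convex domains.

Later work gave nearly sharp rates and Neumann conditions [2, 22], smooth domains of finite type [27], irrational half-spaces [18], and eigenvalue expansions [18, 28]. This theory assumes smooth coefficients; see [15] for a recent account. Qualitative results for oscillating Dirichlet data, with irrationality of the normal replacing curvature, appear in [14] and, for nondivergence equations, in [9]. Both require at least a $C^1$ boundary.

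### 1.2 The exact rate on an arbitrary open set

Let $m=1$ and let $\Omega$ be any nonempty bounded open set. Fix a symmetric positive definite matrix $A_0$ and a number $\Lambda_0\ge2$. Let $\mathcal A$ be the class of symmetric $A$ with $\Lambda_0^{-1}A_0\le A\le\Lambda_0A_0$ and $\hat A=A_0$.

Let $R^A_\varepsilon$ and $R_0$ be the Dirichlet inverses of $L_\varepsilon$ and $L_0$. Extend functions in $H^1_0(\Omega)$ by zero, and define
$$\omega(t)=\sup\bigl\{\|\nabla u(\cdot+h)-\nabla u\|_{L^2(\mathbb R^d)}:\ |h|\le t,\ u=R_0f,\ \|f\|_{L^2(\Omega)}\le1\bigr\}.$$
This quantity involves only the constant-coefficient operator.

**Theorem 1.** *There are $c,C>0$, depending only on $d,A_0,\Lambda_0,\Omega$, such that*
$$c\,\omega(\varepsilon)^2\le\sup_{A\in\mathcal A}\|R^A_\varepsilon-R_0\|_{L^2\to L^2}\le C\,\omega(\varepsilon)^2,\qquad 0<\varepsilon\le1 .$$
*The lower bound already holds for a finite family of real-analytic laminates that does not depend on $\Omega$ or $\varepsilon$.*

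Thus, for $0<s\le1$, the rate $O(\varepsilon^s)$ holds for every $A\in\mathcal A$ if and only if $R_0$ maps $L^2(\Omega)$ into the Besov space $B^{1+s/2}_{2,\infty}(\mathbb R^d)$. In §3.4 we deduce that $O(\varepsilon)$ fails on the slit disc, and that some planar domains admit no power rate.

### 1.3 Lipschitz domains

In the remaining results, $\Omega$ is a bounded Lipschitz domain with outer normal $n$ and surface measure $S$. Put $\delta(x)=\operatorname{dist}(x,\mathbb R^d\setminus\Omega)$. We assume:

**(H)** Either $\hat A$ is symmetric (as it is when $A$ is), or $m=1$ and the boundary condition is Dirichlet.

Let $p=\frac{2d}{d+1}$ and $q=\frac{2d}{d-1}$, so that $q$ is both the dual exponent and the Sobolev exponent of $p$. Let $u_\varepsilon,u\in H^1(\Omega)$ solve $L_\varepsilon u_\varepsilon=L_0u=f\in L^p(\Omega)$ with the same boundary datum $b$. This is either a Dirichlet datum in $H^1(\partial\Omega)$ or a conormal datum in $L^2(\partial\Omega)$. In the Neumann case the data are compatible and solutions have mean zero. Write $\|(f,b)\|$ for the sum of the norms of $f$ and $b$.

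Let $\mathcal M_\varepsilon\nabla u$ be the average of $1_\Omega\nabla u$ over each cell $\varepsilon(k+[0,1)^d)$, $k\in\mathbb Z^d$.

**Theorem 2.** *With $C=C(d,m,\Lambda,\Omega)$,*
$$\|u_\varepsilon-u\|_{L^q(\Omega)}\le C\varepsilon\|(f,b)\|. \tag{1.1}$$
*If $f\in L^2(\Omega)$, then also*
$$\|\delta\,(\nabla u_\varepsilon-T^\varepsilon\mathcal M_\varepsilon\nabla u)\|_{L^2(\Omega)}\le C\varepsilon\bigl(\|f\|_2+\|(f,b)\|\bigr).\tag{1.2}$$

For $g\in L^p(\Omega)$, with mean zero in the Neumann case, let $v_\varepsilon$ and $v$ solve the adjoint problems $L_\varepsilon^*v_\varepsilon=L_0^*v=g$ with zero boundary data. Call a unit vector *rational* if it is a multiple of an integer vector, and *irrational* otherwise.

The next theorem uses constant tensors $\mathsf C_j$, defined in (2.3), and uniformly bounded bilinear forms $\Gamma(n,\theta)$ on $\mathbb M$, defined in (5.5) for $n\in\mathbb S^{d-1}$ and $\theta\in\mathbb T^d$. They do not depend on $\Omega$ or on the data. Set
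$$B(u,v)=\lim_{t\to0}\int_{\{\delta>t\}}\mathsf C_j\partial_j\nabla u\cdot\nabla v,\qquad 
\mathcal B_\varepsilon(u,v)=B(u,v)+\int_{\partial\Omega}\Gamma\bigl(n(x),\tfrac x\varepsilon\bigr)[\nabla u,\nabla v]\,dS .$$

**Theorem 3.** *These forms are well defined, $|\mathcal B_\varepsilon(u,v)|\le C\|(f,b)\|\,\|g\|_p$, and*
$$(u_\varepsilon-u,g)=-\varepsilon\,\mathcal B_\varepsilon(u,v)+o(\varepsilon).\tag{1.3}$$
*Define $W_\varepsilon\in L^q(\Omega)$, with mean zero in the Neumann case, by $(W_\varepsilon,g)=-\mathcal B_\varepsilon(u,v)$. If $f\in L^2(\Omega)$, then*
$$\|u_\varepsilon-u-\varepsilon\chi^\varepsilon\mathcal M_\varepsilon\nabla u-\varepsilon W_\varepsilon\|_{L^2(\Omega)}=o(\varepsilon).\tag{1.4}$$
*There is a continuous function $\bar\Gamma$ on $\mathbb S^{d-1}$ such that $\Gamma(n,\theta)=\bar\Gamma(n)$ for all irrational $n$. Hence $\mathcal B_\varepsilon$ and $W_\varepsilon$ are independent of $\varepsilon$ whenever*
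$$n(x)\ \text{is irrational for a.e. }x\in\partial\Omega .\tag{1.5}$$

Condition (1.5) holds for every strictly convex domain. By Fubini's theorem it also holds for almost every rotation of any Lipschitz domain.

**Corollary 4.** *Let $A$ be symmetric. Let $\lambda>0$ be a Dirichlet or Neumann eigenvalue of $L_0$, with orthonormal eigenbasis $\phi_1,\dots,\phi_\ell$. The corresponding eigenvalues of $L_\varepsilon$ are $\lambda+\varepsilon\beta_{i,\varepsilon}+o(\varepsilon)$, where the $\beta_{i,\varepsilon}$ are the eigenvalues of the symmetric part of the matrix $\bigl(\mathcal B_\varepsilon(\phi_i,\phi_j)\bigr)$. For a simple Dirichlet eigenvalue with $m=1$, under (1.5),*
$$\lambda_\varepsilon=\lambda+\varepsilon\int_{\partial\Omega}\bar\Gamma(n)[n,n]\,(\partial_n\phi_1)^2\,dS+o(\varepsilon).$$

**Theorem 5.** *Let $\Phi\in C^1(\mathbb R^d\times\mathbb T^d;\mathbb R^m)$. Let $L_\varepsilon V_\varepsilon=0$ in $\Omega$, with $V_\varepsilon=\Phi(x,x/\varepsilon)$ on $\partial\Omega$. Let $\bar\Phi(x,\theta)$ be the bounded function defined in (6.1), and let $\bar V_\varepsilon$ solve, by transposition, $L_0\bar V_\varepsilon=0$ with Dirichlet datum $\bar\Phi(x,x/\varepsilon)$. Then $\|V_\varepsilon-\bar V_\varepsilon\|_{L^2(\Omega)}\to0$.*

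*The function $\bar\Phi(x,\theta)$ is independent of $\theta$ when $n(x)$ is irrational. Hence under (1.5) the whole family $V_\varepsilon$ converges in $L^2(\Omega)$.*

Hypothesis (H) is used only for the classical constant-coefficient estimate (4.1). We claim no rate for the remainders in Theorems 3 and 5. Boundary data can homogenize arbitrarily slowly even on smooth domains [1].

## 2. The two-scale identity

Let $\sigma_{ij}\xi=-\sigma_{ji}\xi\in H^1(\mathbb T^d;\mathbb R^m)$ be the usual mean-zero flux correctors [21]. They satisfy $\partial_j\sigma_{ij}\xi=((AT-\hat A)\xi)e_i$. Put
$$M_j\xi=A(\chi\xi\otimes e_j)-\sigma_{ij}\xi\otimes e_i .$$
Then $T,M_j\in L^2(\mathbb T^d)$ and $\chi\in L^q(\mathbb T^d)$, with norms bounded in terms of $d,m,\Lambda$.

On an open set $O$, let $a_\varepsilon(w,\phi)=\int_O A^\varepsilon\nabla w\cdot\nabla\phi$, and define $a_0$ with $\hat A$ in the same way. Let $P$ be an $\mathbb M$-valued Lipschitz function with compact support in $O$, or a Schwartz function if $O=\mathbb R^d$. For $w,\phi\in H^1(O)$,
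$$\nabla(w+\varepsilon\chi^\varepsilon P)=T^\varepsilon P+(\nabla w-P)+\varepsilon\chi^\varepsilon\partial_jP\otimes e_j,\tag{2.1}$$
$$a_\varepsilon(w+\varepsilon\chi^\varepsilon P,\phi)-a_0(w,\phi)=\int F\cdot\nabla\phi,\qquad F=(A^\varepsilon-\hat A)(\nabla w-P)+\varepsilon M_j^\varepsilon\partial_jP.\tag{2.2}$$
Indeed, $((AT-\hat A)^\varepsilon P)e_i=\partial_j(\varepsilon\sigma^\varepsilon_{ij}P)-\varepsilon\sigma_{ij}^\varepsilon\partial_jP$, and the first term is orthogonal to gradients by antisymmetry.

A star marks the objects constructed from the transpose $A^t$, whose homogenized tensor is $\hat A^t$. Define
$$\mathsf C_j\xi\cdot\zeta=\langle M_j\xi\cdot T^*\zeta\rangle .\tag{2.3}$$

## 3. Proof of Theorem 1

In this section $O=\mathbb R^d$, $u=R_0f$ with $\|f\|_2\le1$, $u_\varepsilon=R_\varepsilon^Af$, and $u_h=u(\cdot+h)$. We extend $f$ by zero and use the Fourier kernel $e^{-2\pi ix\cdot\xi}$. Put
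$$E^2=\int|\xi|^2\min(1,\varepsilon^2|\xi|^2)\,|\hat u(\xi)|^2d\xi .$$
By Plancherel's theorem,
$$\|\nabla(u_h-u)\|_2\le C(1+|h|/\varepsilon)E,\qquad E\le C\sup_{|h|\le\varepsilon}\|\nabla(u_h-u)\|_2 .\tag{3.1}$$
For the second inequality, average over $|h|\le\varepsilon$. Thus $\omega(\varepsilon)$ is comparable to $\sup_fE$.

### 3.1 The lower bound

For $k\in\mathbb Z^d\setminus\{0\}$ and $\alpha\in\{0,\frac\pi2,\pi,\frac{3\pi}2\}$, define $A=A_{k,\alpha}$ by
$$A^{-1}=A_0^{-1}+\tau_k\cos(2\pi k\cdot y+\alpha)\,k\otimes k,\qquad\tau_k=(2A_0k\cdot k)^{-1}.$$
Then $\frac12A_0^{-1}\le A^{-1}\le\frac32A_0^{-1}$. For constant $\xi$, the field $A^{-1}A_0\xi$ equals $\xi$ plus a periodic gradient, and its flux is the constant $A_0\xi$. Hence $\hat A=A_0$ and $A\in\mathcal A$.

Let $\Xi=A_0\nabla u$ and $e=\nabla u_\varepsilon-(A^\varepsilon)^{-1}\Xi$. Since $\int\Xi\cdot\nabla u_\varepsilon=(f,u_\varepsilon)$, expanding the square gives the complementary energy identity
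$$\int A^\varepsilon e\cdot e=(f,u-u_\varepsilon)+\tau_k\int\cos(2\pi k\cdot x/\varepsilon+\alpha)\,(k\cdot\Xi)^2 .$$
The last term cancels when we sum over $\alpha$.

Let $\Pi$ be the orthogonal projection of $L^2(\mathbb R^d;\mathbb C^d)$ onto divergence-free fields. It annihilates $\nabla u_\varepsilon-\nabla u$. Using $\|e\|_2\ge\|\Pi e\|_2$, we obtain
$$\sum_\alpha\|R_\varepsilon^{A_{k,\alpha}}-R_0\|\ge c_k\bigl\|\Pi\bigl(e^{2\pi ik\cdot x/\varepsilon}(k\cdot\Xi)k\bigr)\bigr\|_2^2
=4\pi^2c_k\int\frac{|k\cdot A_0\xi|^2\,|k\wedge\xi|^2}{|\xi+k/\varepsilon|^2}\,|\hat u(\xi)|^2d\xi .$$

Since $d\ge2$, for each unit vector $\xi$ some integer $k$ makes the numerator positive. By compactness of the sphere, there is a finite set of $k$ for which the numerators sum to at least $c|\xi|^4$. For these $k$ the denominators are at most $C(|\xi|^2+\varepsilon^{-2})$. The sum of the right-hand sides is therefore at least $cE^2$. Taking the supremum over $f$ proves the lower bound.

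### 3.2 Consequences of positivity

Recall that a function in $H^1(\mathbb R^d)$ whose modulus is bounded by an element of $H^1_0(\Omega)$ belongs to $H^1_0(\Omega)$.

Let $f\ge0$, so that $u\ge0$. Define the bounded functional
$$\mu(\phi)=(f,\phi)-a_0(u,\phi),\qquad\phi\in H^1(\mathbb R^d).$$
It vanishes on $H^1_0(\Omega)$. It is also positive. Indeed, for $\phi\ge0$, testing with $\min(\phi,ju)$ gives
$$(f,\phi)\ge a_0(u,\min(\phi,ju))\ge\int_{\{\phi<ju\}}A_0\nabla u\cdot\nabla\phi,$$
and the last integral tends to $a_0(u,\phi)$ as $j\to\infty$.

Since $\mu(u)=0$, (3.1) gives
$$\mu(u_h+u_{-h})=(f,u_h+u_{-h}-2u)+a_0(u_h-u,u_h-u)\le C|h|+C(1+|h|/\varepsilon)^2E^2.\tag{3.2}$$

We also claim that
$$\omega(t)^2\ge ct,\qquad0<t\le1.\tag{3.3}$$
Choose $g=x_1+\text{const}$, positive on the $1$-neighbourhood of $\Omega$. Put $\psi=R_01$, $v=R_0g$ and $h=te_1$. Positivity of the functionals associated with $\psi$ and $v$ gives
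$$a_0(\psi,v_h)\le\int v=a_0(\psi,v),\qquad a_0(v,\psi_h)\le\int_{\mathbb R^d}g\psi_h=a_0(\psi,v)-t\int\psi .$$
Hence $a_0(\psi_h-\psi,v_h-v)\ge t\int\psi$, which proves (3.3).

### 3.3 The upper bound

The quadratic form $\mathfrak q$ of the self-adjoint operator $R_\varepsilon^A-R_0$ satisfies $\mathfrak q(f)=2\mathfrak q(f_+)+2\mathfrak q(f_-)-\mathfrak q(|f|)$. By (3.3), it therefore suffices to prove
$$|(f,u_\varepsilon-u)|\le C(\varepsilon+E^2)\qquad\text{for }f\ge0.\tag{3.4}$$

By the De Giorgi–Moser theorem, $L:=\|\chi\|_\infty\le C$. Choose an even real Schwartz function $\varphi$ with $\hat\varphi=1$ near $0$ and $\operatorname{supp}\hat\varphi\subset B_{1/4}$. Put $\varphi_\varepsilon=\varepsilon^{-d}\varphi(\cdot/\varepsilon)$ and
$$w=\varphi_\varepsilon*u,\qquad r=\varepsilon\chi^\varepsilon\nabla w,\qquad U=w+r .$$
Then $\|\nabla(u-w)\|_2+\varepsilon\|\nabla^2w\|_2\le CE$ and $\|U-u\|_2\le C\varepsilon$.

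**Step 1: whole-space estimates.** Let $X$ be a product of two derivatives of $w$, and let $\beta\in L^1(\mathbb T^d)$. Poisson summation gives $\int\beta^\varepsilon X=\langle\beta\rangle\int X$. So (2.2), with $P=\nabla w$, yields
$$|a_\varepsilon(U,\phi)-a_0(u,\phi)|\le CE\|\nabla\phi\|_2,\qquad\phi\in H^1(\mathbb R^d).\tag{3.5}$$
Similarly, (2.1) gives, for certain constants $c_{ijk}$,
$$a_\varepsilon(U,U)=a_0(w,w)+\varepsilon c_{ijk}\int\partial_{ij}w\,\partial_kw+O(E^2).$$
Each integral in the middle term vanishes, because three integrations by parts change its sign. Also $a_0(w,w)=a_0(u,u)+O(E^2)$ by Plancherel's theorem. Thus
$$a_\varepsilon(U,U)=(f,u)+O(E^2).\tag{3.6}$$

Finally, $|U|\le\varphi^+_\varepsilon*u$, where $\varphi^+=|\varphi|+L|\nabla\varphi|$ is even and rapidly decreasing. Positivity of $\mu$ and (3.2) give
$$|\mu(U)|\le C(\varepsilon+E^2).\tag{3.7}$$

**Step 2: restoring the boundary condition.** We truncate the corrector by the solution itself, which requires no regularity of $\partial\Omega$. Let
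$$\tilde r=\max(-u,\min(r,u)),\qquad\tilde U=u+\tilde r\in H^1_0(\Omega).$$
We claim that
$$\|\nabla(U-\tilde U)\|_2\le CE.\tag{3.8}$$

Let $h$ range over the $2d$ vectors $\pm(L+1)\sqrt d\,\varepsilon e_j$, and put
$$\rho_h=u_h-u-h\cdot\nabla w,\qquad\psi=\varepsilon^{-1}\sum_h|\rho_h| .$$
Since $|\hat\rho_h|\le C\min(1,\varepsilon^2|\xi|^2)|\hat u|$, we have $\|\psi\|_2+\varepsilon\|\nabla\psi\|_2\le CE$.

At each point, one of these vectors satisfies $h\cdot\nabla w\le-(L+1)\varepsilon|\nabla w|$. On the set $\{u<|r|\}$ we have $u\le L\varepsilon|\nabla w|$. For this $h$ it follows that
$$0\le u_h=u+h\cdot\nabla w+\rho_h\le-\varepsilon|\nabla w|+\rho_h .$$
Hence $|\nabla w|\le\psi$ a.e. on $\{u<|r|\}$. Since $r-\tilde r=(r-u)_+-(-r-u)_+$,
$$|\nabla(r-\tilde r)|\le1_{\{u<|r|\}}(|\nabla r|+|\nabla u|)\le(1+|(\nabla\chi)^\varepsilon|)\psi+C\varepsilon|\nabla^2w|+|\nabla(u-w)| .$$
Now (3.8) follows from the multiplier inequality of Zhikov and Pastukhova [25],
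$$\|(\nabla\chi)^\varepsilon\psi\|_2\le C(\|\psi\|_2+\varepsilon\|\nabla\psi\|_2).$$
This inequality is obtained by testing the rescaled corrector equation with $\chi^\varepsilon\psi^2$ and using $\chi\in L^\infty$.

**Step 3: conclusion.** Take $\phi=\tilde U-u_\varepsilon\in H^1_0(\Omega)$ in (3.5). Since $a_0(u,\phi)=a_\varepsilon(u_\varepsilon,\phi)$, (3.8) gives $\|\nabla\phi\|_2\le CE$. Hence $z=U-u_\varepsilon$ satisfies $\|\nabla z\|_2\le CE$. By (3.5) again,
$$(f,u_\varepsilon)=a_\varepsilon(U-z,U-z)=a_\varepsilon(U,U)-2a_0(u,z)+O(E^2).$$
Moreover $a_0(u,z)=(f,U)-\mu(U)-(f,u_\varepsilon)$. Therefore
$$(f,u_\varepsilon)=2(f,U)-2\mu(U)-a_\varepsilon(U,U)+O(E^2).$$
Together with (3.6), (3.7) and $\|U-u\|_2\le C\varepsilon$, this proves (3.4). ∎

### 3.4 Two examples

Take $d=2$ and $A_0=I$.

*The slit disc.* Let $\Omega=B_1\setminus([0,1)\times\{0\})$. Let $u$ be $r^{1/2}\sin(\vartheta/2)$ times a radial cutoff. Then $u\in H^1_0(\Omega)$ and $\Delta u\in L^2(\Omega)$. Near the tip, $\partial_2u=\frac12r^{-1/2}\cos(\vartheta/2)$, which changes sign across the slit. Hence
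$$\omega(t)^2\ge ct\int_t^{c}\frac{dx_1}{x_1}.$$
The worst-case error is therefore at least $c\,\varepsilon\log(1/\varepsilon)$ for small $\varepsilon$.

*No power rate.* Remove from $B_1$ the origin and a sequence of disjoint closed discs converging to it. Take the discs so small that the origin is Wiener irregular. If $\omega(t)\le Ct^s$ for some $s>0$, Sobolev embedding makes $R_01$ continuous on $\mathbb R^2$. It vanishes on the discs, hence at the origin. It is then a barrier at the origin, a contradiction.

## 4. Proof of Theorem 2

We follow the duality scheme of [12, 23, 20]. The additional ingredient is Lemma 4.2, which exploits cancellation in the one term that diverges logarithmically when estimated in absolute value.

Here $O=\Omega$ and $\Sigma_t=\{x\in\Omega:\delta(x)<t\}$. We normalize $\|(f,b)\|\le1$ and $\|g\|_p\le1$.

### 4.1 Classical facts

Let $N$ be the nontangential maximal operator, with a large fixed aperture. Call a measure $\nu$ *admissible* if $\nu(B_r(x))\le Cr^{d-1}$ for all balls. Examples are $S$ and, uniformly in $t$, the measures $t^{-1}1_{\Sigma_t}dx$. For admissible $\nu$,
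$$\int|X|^2d\nu\le C\|X\|^2_{W^{1,p}(\mathbb R^d)},\qquad\int_\Omega|X|^2d\nu\le C\|NX\|^2_{L^2(\partial\Omega)} .\tag{4.0}$$
The first is the Maz'ya–Meyers–Ziemer inequality $\int|\phi|\,d\nu\le C\|\nabla\phi\|_1$ applied to $\phi=|X|^2$. The second is Carleson's inequality.

Write $u=u_1+u_2$, where $u_1$ is the $L_0$-Newtonian potential of $1_\Omega f$, cut off away from $\overline\Omega$. Then $\|u_1\|_{W^{2,p}(\mathbb R^d)}\le C$ and $\|\nabla u_1\|_{L^2(\partial\Omega)}\le C$. Also $L_0u_2=0$ in $\Omega$.

We use the $L^2$ theory of the regularity and Neumann problems for symmetric constant-coefficient systems on Lipschitz domains, together with the square function estimate ([8, 10, 7]; see [21, Ch. 8]). It states that $\nabla u_2$ has nontangential limits a.e., and that
$$\|N(\nabla u_2)\|_{L^2(\partial\Omega)}+\|\delta^{1/2}\nabla^2u_2\|_{L^2(\Omega)}+\|\nabla u_2\|_{L^q(\Omega)}\le C.\tag{4.1}$$
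The last bound follows from the first two, since these control $\nabla u_2$ in $H^{1/2}(\Omega)\subset L^q(\Omega)$. When $m=1$, $L_0$ depends only on the symmetric part of $\hat A$. So (4.1) holds under (H), for both $u$ and $v$.

The boundary value of $\nabla u$ means the trace of $\nabla u_1$ plus the nontangential limit of $\nabla u_2$. Its norm in $L^2(\partial\Omega)$ is at most $C$.

### 4.2 The approximation

Let $K=4\sqrt d$. Fix a smooth $\eta:\mathbb R\to[0,1]$ with $\eta=0$ on $(-\infty,K]$ and $\eta=1$ on $[2K,\infty)$. Let $S_\varepsilon$ be convolution with a standard even mollifier supported in $B_\varepsilon$. Put
$$\eta_\varepsilon=\eta(\delta/\varepsilon),\qquad G=S_\varepsilon\nabla u_1+\nabla u_2,\qquad P=\eta_\varepsilon G,\qquad z=u+\varepsilon\chi^\varepsilon P-u_\varepsilon .$$

Let $\Omega_\varepsilon$ be the union of the $\varepsilon$-cells that meet $\{\delta\ge K\varepsilon\}$. At every point $x$ of such a cell, the cell's diameter is at most $\delta(x)/3$. Let $X^\#$ equal the supremum of $|X|$ on each cell of $\Omega_\varepsilon$, and $0$ elsewhere. For Lipschitz $X$ supported in $\overline{\Omega_\varepsilon}$, working cell by cell gives
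$$\|\beta^\varepsilon X\|_s\le\|\beta\|_{L^s(\mathbb T^d)}\|X^\#\|_s,\qquad\Bigl|\int(\beta^\varepsilon-\langle\beta\rangle)X\Bigr|\le C\varepsilon\|\beta\|_{L^1(\mathbb T^d)}\|(\nabla X)^\#\|_1 .\tag{4.2}$$

Define $H$ on each cell $\square$, and $D$ on $\Omega$, by
$$H^p=\varepsilon^{-d}\int_{3\square}|\nabla^2u_1|^p,\qquad D(x)^2=\delta(x)^{-d}\int_{B(x,\delta(x)/2)}|\nabla^2u_2|^2 .$$

**Lemma 4.1.**

(a) *For $t>0$, $\|\nabla u\|_{L^2(\Sigma_t)}+\|G^\#\|_{L^2(\Sigma_t)}\le Ct^{1/2}$. Also $\|G^\#\|_q\le C$ and $\|\delta^{-1}G^\#\|_2\le C\varepsilon^{-1/2}$.*

(b) *On each cell $\square$ of $\Omega_\varepsilon$,*
$$\varepsilon^{-d}\!\int_\square|\nabla u-G|^2\le C\varepsilon^2H^2,\qquad(S_\varepsilon\nabla^2u_1)^\#\le CH,\qquad(\nabla^2u_2)^\#+\delta\,(\nabla^3u_2)^\#\le CD .$$

(c) *$\|H\|_p+\varepsilon^{1/2}\|H\|_2+\|\delta^{1/2}D\|_2\le C$. The numbers $\varkappa_\varepsilon=\varepsilon^{1/2}\|D\|_{L^2(\Omega_\varepsilon)}$ satisfy $\varkappa_\varepsilon\le C$ and $\varkappa_\varepsilon\to0$.*

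*Proof.* (a) The function $(S_\varepsilon\nabla u_1)^\#$ is bounded by a multiple of the average of $|\nabla u_1|$ over $B(x,K\varepsilon)$. As a function of $x$, this average is bounded in $W^{1,p}\subset L^q$. The function $(\nabla u_2)^\#$ is bounded by a multiple of the average of $|\nabla u_2|$ over $B(x,\delta(x)/2)$. Now use (4.0) and (4.1). The last bound follows by summing over dyadic layers $\delta\sim2^j\varepsilon$.

(b) Use the Sobolev–Poincaré inequality, Hölder's inequality, and interior estimates for $L_0$, respectively.

(c) Use the inclusion $\ell^p\subset\ell^2$, the identity $d(\frac1p-\frac12)=\frac12$, Fubini's theorem and (4.1). Finally, $\varkappa_\varepsilon^2\le\int_{\{\delta>\varepsilon\}}(\varepsilon/\delta)\,\delta D^2$, which tends to $0$ by dominated convergence. ∎

By (2.2), $a_\varepsilon(z,\phi)=\int F\cdot\nabla\phi$ for all $\phi$ in the energy space, which is $H^1_0(\Omega)$ or $H^1(\Omega)$. The function $z$ lies in that space. Here $F=F_0+F_1+F_2$, with
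$$\begin{aligned}
F_0&=(1-\eta_\varepsilon)(A^\varepsilon-\hat A)\nabla u+\varepsilon(\partial_j\eta_\varepsilon)M_j^\varepsilon G,\\
F_1&=\eta_\varepsilon(A^\varepsilon-\hat A)(\nabla u-G)+\varepsilon\eta_\varepsilon M_j^\varepsilon S_\varepsilon\partial_j\nabla u_1,\\
F_2&=\varepsilon\eta_\varepsilon M_j^\varepsilon\partial_j\nabla u_2 .
\end{aligned}$$
The field $F_0$ vanishes outside $\Sigma_{2K\varepsilon}$. Lemma 4.1 gives
$$\|F_0\|_2\le C\varepsilon^{1/2},\qquad\|F_1\|_2\le C\varepsilon\|H\|_2\le C\varepsilon^{1/2},\qquad\|F_2\|_2\le C\varepsilon^{1/2}\varkappa_\varepsilon .\tag{4.3}$$
The last two terms in (2.1) split in the same way and obey the same bounds. The energy estimate now gives
$$\|\nabla z\|_2+\|\nabla u_\varepsilon-T^\varepsilon P\|_2\le C\varepsilon^{1/2},\qquad\|\nabla u_\varepsilon\|_{L^2(\Sigma_t)}\le Ct^{1/2}\quad(t\ge\varepsilon).\tag{4.4}$$
All of this also applies to $v$ and $v_\varepsilon$. We denote the corresponding objects by $G^*,P^*,z^*,F^*$.

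### 4.3 A bilinear estimate

The next lemma is a version of Dahlberg's bilinear estimate [6].

**Lemma 4.2.** *Let $Y=Y_1+Y_2$ be a scalar function with*
$$\|Y_1\|_{W^{1,p}(\mathbb R^d)}+\|NY_2\|_{L^2(\partial\Omega)}+\|\delta^{1/2}\nabla Y_2\|_{L^2(\Omega)}\le1 .$$
*Let $0\le\vartheta_t\le1$ vanish on $\Sigma_{c_1t}$ and equal $1$ on $\Omega\setminus\Sigma_{c_2t}$, for fixed $c_1,c_2>0$. Then $|\int_\Omega\vartheta_tY\nabla^2u_2|\le C$. As $t\to0$ the integral has a limit, which does not depend on the choice of $\vartheta_t$.*

*Proof.* By (4.0) and the Cauchy–Schwarz inequality, changing $\vartheta_t$ changes the integral by at most $C\|\delta^{1/2}\nabla^2u_2\|_{L^2(\Sigma_{Ct})}$. This is bounded and tends to $0$, so we may choose the cutoff.

By a partition of unity, we may assume that $Y$ is supported in a small boundary chart, in which $\Omega=\{x_d>\psi(x')\}$. We use the Dahlberg–Kenig–Stein regularized distance $\rho$ (see [6, 7]). It is defined by
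$$x_d=C_0\rho+(\varphi_\rho*\psi)(x'),$$
where $\varphi$ is a standard even mollifier on $\mathbb R^{d-1}$ and $C_0$ is large. In the chart, $\rho$ is comparable to $\delta$, $c\le|\nabla\rho|\le C$, $|\nabla^2\rho|\le C/\delta$, and $\nu=\delta|\nabla^2\rho|^2dx$ is a Carleson measure. Hence $\nu$ is admissible. Take $\vartheta_t=1_{\{\rho>t\}}$.

Write $L_0=-\hat A_{ij}\partial_{ij}$ with $m\times m$ matrices $\hat A_{ij}$. For $e\in\mathbb R^d\setminus\{0\}$, consider the following linear map on symmetric arrays $X_{ij}\in\mathbb R^m$:
$$X\longmapsto\bigl((e_iX_{jk}-e_jX_{ik})_{i,j,k},\ \hat A_{ij}X_{ij}\bigr).$$
It is injective. If the first component vanishes, symmetry gives $X_{ij}=e_ie_ja$ for some $a\in\mathbb R^m$. If the second also vanishes, ellipticity gives $a=0$. So the map has a left inverse that is smooth in $e$.

Take $e=\nabla\rho$ and $X=\nabla^2u_2$. Since $L_0u_2=0$, every entry of $\nabla^2u_2$ is a finite sum of terms
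$$\beta(\nabla\rho)\,(\partial_i\rho\,\partial_jU-\partial_j\rho\,\partial_iU),$$
where $\beta$ is smooth away from $0$ and $U$ is an entry of $\nabla u_2$.

Put $\tilde Y=\beta(\nabla\rho)Y$. Since $1_{\{\rho>t\}}\nabla\rho=\nabla(\rho-t)_+$, integration by parts gives
$$\int_{\{\rho>t\}}\tilde Y(\partial_i\rho\,\partial_jU-\partial_j\rho\,\partial_iU)=\int(\rho-t)_+(\partial_iU\,\partial_j\tilde Y-\partial_jU\,\partial_i\tilde Y).$$
Uniformly in $t$, the last integrand is bounded by $C\delta|\nabla^2u_2|\,(|\nabla Y_1|+|\nabla Y_2|+|\nabla^2\rho||Y|)$. The integral of this majorant is at most
$$C\|\delta\nabla^2u_2\|_q\|\nabla Y_1\|_p+C\|\delta^{1/2}\nabla^2u_2\|_2\bigl(\|\delta^{1/2}\nabla Y_2\|_2+\|Y\|_{L^2(\nu)}\bigr)\le C .$$
Here we used (4.0), (4.1) and the interior estimate $\|\delta\nabla^2u_2\|_q\le C\|\nabla u_2\|_q$. Dominated convergence gives the limit. ∎

Apply the lemma to the entries of $\nabla v=\nabla v_1+\nabla v_2$. Since also $\|\nabla^2u_1\|_p\|\nabla v\|_q\le C$, the limit $B(u,v)$ exists and $|B(u,v)|\le C$.

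### 4.4 Duality

We have
$$(z,g)=a_\varepsilon(z,v_\varepsilon)=\int(F_0+F_1+F_2)\cdot\nabla v_\varepsilon .\tag{4.5}$$
The $F_0$ term is $O(\varepsilon)$ by (4.3) and (4.4). In the other two terms we replace $\nabla v_\varepsilon$ by $T^{*\varepsilon}P^*$, at a cost of at most $C\varepsilon^{1/2}\|F_i\|_2$.

The Cauchy–Schwarz inequality on each cell gives
$$\Bigl|\int F_1\cdot T^{*\varepsilon}P^*\Bigr|\le C\varepsilon\int H\,G^{*\#}\le C\varepsilon\|H\|_p\|G^{*\#}\|_q\le C\varepsilon .$$

In $F_2\cdot T^{*\varepsilon}P^*$ the periodic factor is in $L^1(\mathbb T^d)$ and has mean $\mathsf C_j$. Apply (4.2) to $X=\eta_\varepsilon^2\nabla^2u_2\otimes G^*$. Since $|\nabla\eta_\varepsilon|\le C/\delta$, Lemma 4.1 gives
$$\varepsilon\|(\nabla X)^\#\|_1\le C\varepsilon\|D\|_{L^2(\Omega_\varepsilon)}\,\|\delta^{-1}G^{*\#}+(\nabla G^*)^\#\|_2\le C\varkappa_\varepsilon .$$
Therefore
$$\frac1\varepsilon\int F_2\cdot\nabla v_\varepsilon=\int\eta_\varepsilon^2\,\mathsf C_j\partial_j\nabla u_2\cdot(S_\varepsilon\nabla v_1+\nabla v_2)+O(\varkappa_\varepsilon).\tag{4.6}$$
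This is bounded by Lemma 4.2.

Thus $|(z,g)|\le C\varepsilon$. Also $\|\chi^\varepsilon P\|_q\le C$ by (4.2). Hence $|(u_\varepsilon-u,g)|\le C\varepsilon$, which proves (1.1). It follows that $\|z\|_q\le C\varepsilon$.

Now suppose also that $\|f\|_2\le1$. Then $\|H\|_2\le C$, and Lemma 4.1 gives $\|\delta F\|_2\le C\varepsilon$. The same weighted bound holds for the last two terms in (2.1). Following [12], test the equation for $z$ with $\delta^2z$ to get
$$\|\delta\nabla z\|_2\le C(\|z\|_2+\|\delta F\|_2)\le C\varepsilon .\tag{4.7}$$
Hence $\|\delta(\nabla u_\varepsilon-T^\varepsilon P)\|_2\le C\varepsilon$.

On cells where $\eta_\varepsilon\equiv1$, Lemma 4.1(b) gives $(P-\mathcal M_\varepsilon\nabla u)^\#\le C\varepsilon(H+D)$. The other cells meet $\Omega$ only within $\Sigma_{3K\varepsilon}$, where Lemma 4.1(a) applies. So for $\beta\in L^2(\mathbb T^d)$,
$$\|(\delta+\varepsilon^{1/2})\,\beta^\varepsilon(P-\mathcal M_\varepsilon\nabla u)\|_{L^2(\Omega)}\le C\varepsilon\|\beta\|_2 .\tag{4.8}$$
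Taking $\beta=T$ proves (1.2). ∎

## 5. The boundary layer

We compute the $F_0$ term in (4.5) by blowing up at almost every boundary point. In this section, fields on $\Omega$ or on a half-space, including gradients, are extended by zero.

### 5.1 Half-space problems

Put $\mathbb H_n=\{y\cdot n<0\}$, $B_R^-=B_R\cap\mathbb H_n$, $\eta_n(y)=\eta(-y\cdot n)$ and $\beta_\theta(y)=\beta(\theta+y)$.

We use the large-scale boundary Lipschitz estimate, which requires neither smoothness nor symmetry of $A$ ([21, Chs. 5 and 6], after [4, 3]). Suppose $Z\in H^1(B_R^-)$ solves $\operatorname{div}(A^t_\theta\nabla Z)=0$, with zero Dirichlet or zero conormal data on the flat boundary. Then
$$r^{-d}\int_{B_r^-}|\nabla Z|^2\le C(d,m,\Lambda)\,R^{-d}\int_{B_R^-}|\nabla Z|^2,\qquad1\le r\le R.\tag{5.1}$$

For $\xi\in\mathbb M$, define on $\mathbb H_n$
$$F^\xi_{n,\theta}=(1-\eta_n)(A_\theta-\hat A)\xi+(\partial_j\eta_n)M_{j,\theta}\,\xi .$$
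This field is supported in the strip $\{-2K\le y\cdot n\le0\}$. Let $F^{*\zeta}_{n,\theta}$ be its analogue for $A^t$. Consider the problem
$$\int_{\mathbb H_n}A^t_\theta\nabla Z\cdot\nabla\phi=\int_{\mathbb H_n}F^{*\zeta}_{n,\theta}\cdot\nabla\phi .\tag{5.2}$$
In the Neumann case $\phi$ ranges over $C_c^\infty(\mathbb R^d)$. In the Dirichlet case $\phi$ ranges over $C_c^\infty(\mathbb H_n)$, and we require $Z=0$ on $\partial\mathbb H_n$.

**Lemma 5.1.** *Problem (5.2) has a solution $Z=Z^\zeta_{n,\theta}$ satisfying*
$$\int_{B_R^-}|\nabla Z|^2\le C|\zeta|^2R^{d-1},\qquad R\ge1.\tag{5.3}$$
*Its gradient is unique. It is linear in $\zeta$, and continuous in $(n,\theta)$ with values in $L^2_{\rm loc}(\mathbb R^d)$. For $\tau\perp n$, we have $\nabla Z^\zeta_{n,\theta+\tau}=\nabla Z^\zeta_{n,\theta}(\cdot+\tau)$.*

*Proof.* Let $|\zeta|=1$. Split $F^{*\zeta}_{n,\theta}$ into its restrictions to $B_2$ (index $k=0$) and to $B_{2^{k+1}}\setminus B_{2^k}$ (indices $k\ge1$). Let $Z_k$ be the corresponding finite-energy solutions, given by the Lax–Milgram theorem. Then $\|\nabla Z_k\|_2^2\le C2^{k(d-1)}$.

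If $1\le R<2^k$, (5.1) gives $\|\nabla Z_k\|^2_{L^2(B_R^-)}\le CR^d2^{-k}$. So $\sum_k\nabla Z_k$ converges in $L^2_{\rm loc}$, uniformly in $(n,\theta)$, and the sum satisfies (5.3).

Each $\nabla Z_k$ is continuous in $(n,\theta)$. To see this, rotate to a fixed half-space. The coefficients are then bounded and depend continuously on the parameters locally in measure, while the right side depends continuously in $L^2$.

Uniqueness follows from (5.1) by letting $R\to\infty$. Linearity and the translation property follow from uniqueness. ∎

Define
$$\Psi^\zeta_{n,\theta}(y)=\zeta y+\eta_n(y)\chi^*_\theta(y)\zeta-Z^\zeta_{n,\theta}(y).$$

### 5.2 Tangential averages

For $\gamma\in C(\mathbb T^d)$, let $\mathcal P_n\gamma(\theta)$ be the limit, as $R\to\infty$, of the average of $\gamma(\theta+\tau)$ over $B'_R=\{\tau\in n^\perp:|\tau|<R\}$. This operation keeps $e^{2\pi ik\cdot\theta}$ if $k\in\mathbb Rn$ and annihilates it otherwise. By density, the limit exists uniformly and $\mathcal P_n$ is a contraction of $C(\mathbb T^d)$. For irrational $n$, $\mathcal P_n\gamma=\langle\gamma\rangle$.

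Call a family $j_\theta$ *stationary* if $j_{\theta+\tau}=j_\theta(\cdot+\tau)$ for all $\tau\perp n$. Suppose that $j_\theta$ is stationary, supported in the strip, and continuous in $\theta$ with values in $L^1_{\rm loc}$. Its integral per unit area is
$$\mathcal E_n[j_\theta]=\lim_{R\to\infty}\frac1{|B'_R|}\int_{B'_R+\mathbb Rn}j_\theta\,dy .$$

To see that this limit exists, fix a radial smooth $\kappa\ge0$, equal to $1$ on $B_{3K}$ and supported in $B_{4K}$. On the strip put
$$\kappa_n(y)=\kappa(y)\Big/\int_{n^\perp}\kappa(y-\tau)\,d\tau .$$
The tangential translates of $\kappa_n$ integrate to $1$. So on the strip, $\int_{B'_R}\kappa_n(y-\tau)\,d\tau$ differs from the indicator of $B'_R+\mathbb Rn$ only within distance $4K$ of the lateral boundary. Since $j_\theta$ is uniformly locally integrable, stationarity gives
$$\mathcal E_n[j_\theta]=\mathcal P_n\gamma(\theta),\qquad\text{where }\gamma(\theta)=\int\kappa_nj_\theta .\tag{5.4}$$

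We now define
$$\Gamma(n,\theta)[\xi,\zeta]=\mathcal E_n\bigl[F^\xi_{n,\theta}\cdot\nabla\Psi^\zeta_{n,\theta}\bigr].\tag{5.5}$$
By Lemma 5.1, the corresponding function $\gamma$ is jointly continuous in $(n,\theta)$. Hence $\Gamma$ is bounded and Borel, and $\bar\Gamma(n)=\langle\gamma(n,\cdot)\rangle$ is continuous. Moreover $\Gamma(n,\theta)=\bar\Gamma(n)$ for irrational $n$.

**Lemma 5.2.** *If $\gamma\in L^1(\partial\Omega;C(\mathbb T^d))$, then*
$$\int_{\partial\Omega}(\gamma-\mathcal P_{n(x)}\gamma)(x,x/\varepsilon)\,dS\to0 .$$

*Proof.* By density we may take $\gamma=\phi(x)e^{2\pi ik\cdot\theta}$. The integral is then
$$\int_{\{k\notin\mathbb Rn(x)\}}\phi(x)\,e^{2\pi ik\cdot x/\varepsilon}\,dS .$$
On this set the tangential gradient of $x\mapsto k\cdot x$ is nonzero. By the coarea formula, this map pushes the restriction of $\phi\,dS$ to an absolutely continuous measure on $\mathbb R$. Apply the Riemann–Lebesgue lemma. ∎

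### 5.3 The blow-up

Let $g\in C_c^\infty(\Omega)$, so that $v_1$ is smooth. For $x\in\partial\Omega$, write $X^\flat(y)=X(x+\varepsilon y)$. Call $x$ *good* if:

- the boundary graph is differentiable at $x$, and $x$ is a Lebesgue point of its gradient;
- $\nabla v$ has a nontangential limit $\zeta$ at $x$, for every aperture;
- the Hardy–Littlewood maximal function of $N(\nabla v)^2$ on $\partial\Omega$ is finite at $x$.

Almost every point is good. Fix a good point $x$, put $n=n(x)$, and let $\varepsilon\to0$ along a sequence for which $x/\varepsilon\to\theta$ in $\mathbb T^d$.

The rescaled domains $(\Omega-x)/\varepsilon$ converge locally to $\mathbb H_n$, and their surface measures converge weakly to that of $n^\perp$. Nearest boundary points converge as well. Hence $\eta_\varepsilon^\flat\to\eta_n$ and $(\varepsilon\nabla\eta_\varepsilon)^\flat\to\nabla\eta_n$, boundedly and a.e.

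On compact subsets of $\mathbb H_n$, nontangential convergence and interior estimates give the uniform limits
$$(\nabla v)^\flat\to\zeta,\qquad(G^*)^\flat\to\zeta,\qquad(\varepsilon\nabla G^*)^\flat\to0 .$$
The third property of good points gives $\varepsilon^{-d}\int_{B(x,R\varepsilon)\cap\Sigma_{s\varepsilon}}|\nabla v|^2\le C_{x,R}\,s$. Therefore $(\nabla v)^\flat\to1_{\mathbb H_n}\zeta$ in $L^2_{\rm loc}(\mathbb R^d)$.

Finally, $(\beta^\varepsilon)^\flat\to\beta_\theta$ in $L^2_{\rm loc}$ for every $\beta\in L^2(\mathbb T^d)$. It follows that, in $L^2_{\rm loc}(\mathbb R^d)$,
$$(F^*)^\flat\to F^{*\zeta}_{n,\theta},\qquad(\nabla v_\varepsilon+\nabla z^*)^\flat\to\nabla\Psi^\zeta_{n,\theta}+\nabla Z^\zeta_{n,\theta}.\tag{5.6}$$

**Proposition 5.3.** *Let $J_\varepsilon\in L^2(\Omega;\mathbb M)$ vanish outside $\Sigma_{2K\varepsilon}$. For a.e. $x\in\partial\Omega$, let $J_{x,\theta}$ be a stationary family supported in the strip for $n(x)$. Suppose that it is continuous in $\theta$ and measurable in $x$, with values in $L^2_{\rm loc}$. Assume:*

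1. *the functions $x\mapsto\|J_\varepsilon^\flat\|^2_{L^2(B_{4K})}$ are uniformly integrable on $\partial\Omega$;*
2. *$x\mapsto\sup_\theta\|J_{x,\theta}\|_{L^2(B_{4K})}$ belongs to $L^2(\partial\Omega)$;*
3. *for a.e. $x$, $J_\varepsilon^\flat\to J_{x,\theta}$ in $L^2_{\rm loc}$ along every sequence with $\varepsilon\to0$ and $x/\varepsilon\to\theta$.*

*Then*
$$\frac1\varepsilon\int_\Omega J_\varepsilon\cdot\nabla v_\varepsilon=\int_{\partial\Omega}\mathcal E_{n(x)}\bigl[J_{x,x/\varepsilon}\cdot\nabla\Psi^{\nabla v(x)}_{n(x),x/\varepsilon}\bigr]dS+o(1).$$

*Proof.* **Step 1: reduction.** Put
$$\varpi_\varepsilon(X)=\varepsilon^{1-d}\int_{\partial\Omega}\kappa\Bigl(\frac{X-x}\varepsilon\Bigr)dS(x).$$
This weight is bounded below on $\Sigma_{2K\varepsilon}$. By Fubini's theorem,
$$\frac1\varepsilon\int_\Omega J_\varepsilon\cdot\nabla v_\varepsilon=\int_{\partial\Omega}I_\varepsilon\,dS,\qquad I_\varepsilon(x)=\int\frac\kappa{\varpi_\varepsilon^\flat}\,J_\varepsilon^\flat\cdot(\nabla v_\varepsilon)^\flat\,dy .$$
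At good points, $\varpi_\varepsilon^\flat(y)\to\int_{n^\perp}\kappa(y-\tau)\,d\tau$ locally uniformly.

Define
$$\gamma(x,\theta)=\int\kappa_{n(x)}J_{x,\theta}\cdot\nabla\Psi^{\nabla v(x)}_{n(x),\theta},\qquad\Delta_\varepsilon(x)=|I_\varepsilon(x)-\gamma(x,x/\varepsilon)| .$$
By hypothesis 2, $\gamma\in L^1(\partial\Omega;C(\mathbb T^d))$. By Lemma 5.2 and (5.4), it suffices to prove that $\Delta_\varepsilon\to0$ in $L^1(\partial\Omega)$.

For any field $X$ on $\Omega$, Fubini's theorem also gives
$$\int_{\partial\Omega}\|X^\flat\|^2_{L^2(B_R)}dS\le CR^{d-1}\varepsilon^{-1}\|X\|^2_{L^2(\Sigma_{R\varepsilon})}.\tag{5.7}$$
By (4.4), the functions $\|(\nabla v_\varepsilon)^\flat\|_{L^2(B_{4K})}$ are therefore bounded in $L^2(\partial\Omega)$. With hypothesis 1, this shows that $\Delta_\varepsilon$ is uniformly integrable. It remains to prove convergence in measure, along an arbitrary fixed sequence $\varepsilon\to0$.

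**Step 2: points of small energy.** For $R\ge4K$ put
$$e_{\varepsilon,R}(x)=R^{-d}\|(\nabla z^*)^\flat\|^2_{L^2(B_R)} .$$
By (5.7) and (4.4), $\int_{\partial\Omega}e_{\varepsilon,R}\,dS\le C/R$. Hence, uniformly in $\varepsilon$,
$$S\{e_{\varepsilon,R}>R^{-1/2}\}\le CR^{-1/2}.\tag{5.8}$$

We claim that for a.e. $x$, along any subsequence on which $e_{\varepsilon,R}(x)\le R^{-1/2}$,
$$\limsup\Delta_\varepsilon(x)\le C(x)R^{-1/4},\qquad C(x)=C(1+|\nabla v(x)|)\sup_\theta\|J_{x,\theta}\|_{L^2(B_{4K})}.\tag{5.9}$$

Pass to a further subsequence that realizes the upper limit, on which $x/\varepsilon\to\theta$ and $(\nabla z^*)^\flat$ converges weakly in $L^2(B_R)$. The weak limit vanishes outside $\mathbb H_n$ and is curl-free in $B_R^-$. So it equals $\nabla Z'$ for some $Z'\in H^1(B_R^-)$. In the Dirichlet case it is curl-free in all of $B_R$, so we may take $Z'=0$ on the flat boundary.

The rescaled coefficients converge boundedly in measure. By (5.6), the equation for $z^*$ passes to the limit, and $Z'$ satisfies (5.2) for test functions supported in $B_R$.

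Write $Z=Z^\zeta_{n,\theta}$. Then $Z'-Z$ solves the homogeneous problem in $B_R^-$. By (5.1) and (5.3),
$$\|\nabla(Z'-Z)\|_{L^2(B^-_{4K})}\le C(R^{-1/4}+|\zeta|R^{-1/2}).$$
By (5.6), $(\nabla v_\varepsilon)^\flat$ converges weakly to $\nabla\Psi^\zeta_{n,\theta}+\nabla(Z-Z')$. The other factors in $I_\varepsilon(x)$ converge strongly, and $\gamma(x,x/\varepsilon)\to\gamma(x,\theta)$. This proves (5.9).

**Step 3: conclusion.** Fix $s>0$. By (5.9), the indicator of the set
$$\{\Delta_\varepsilon>s,\ \ e_{\varepsilon,R}\le R^{-1/2},\ \ C(x)R^{-1/4}<s\}$$
tends to zero a.e. Together with (5.8), this gives
$$\limsup_{\varepsilon\to0}S\{\Delta_\varepsilon>s\}\le CR^{-1/2}+S\{C(x)\ge sR^{1/4}\}.$$
Let $R\to\infty$. ∎

## 6. The first-order term

### Proof of Theorem 3

The bound on $\mathcal B_\varepsilon$ and the properties of $\Gamma$ follow from §4.1, §4.3 and §5.2. By that bound and Theorem 2, it suffices to prove (1.3) for $f,g\in C_c^\infty(\Omega)$. In the Neumann case the approximation is chosen to preserve the integrals of $f$ and $g$. Then $u_1$ and $v_1$ are smooth.

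By (4.2), $(\chi^\varepsilon P,\phi)\to0$ for every $\phi\in C_c^\infty(\Omega)$. So $\chi^\varepsilon P\rightharpoonup0$ in $L^q$, and it remains to evaluate the three terms of (4.5).

*The term $F_2$.* We have $\varkappa_\varepsilon\to0$ and $S_\varepsilon\nabla v_1\to\nabla v_1$ in $W^{1,p}$. So (4.6) and Lemma 4.2 give
$$\frac1\varepsilon\int F_2\cdot\nabla v_\varepsilon\to\lim_{t\to0}\int_{\{\delta>t\}}\mathsf C_j\partial_j\nabla u_2\cdot\nabla v .$$

*The term $F_1$.* Now $\|F_1\|_2=O(\varepsilon)$, so replacing $\nabla v_\varepsilon$ by $T^{*\varepsilon}P^*$ costs $O(\varepsilon^{3/2})$. Since the mollifier is even, $\nabla u-G=O(\varepsilon^2)$ uniformly. Applying (4.2) and Lemma 4.1 to the remaining part gives
$$\frac1\varepsilon\int F_1\cdot\nabla v_\varepsilon=\int\eta_\varepsilon^2\,\mathsf C_jS_\varepsilon\partial_j\nabla u_1\cdot G^*+O(\varepsilon^{1/2})\to\int_\Omega\mathsf C_j\partial_j\nabla u_1\cdot\nabla v .$$
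These two limits add up to $B(u,v)$.

*The term $F_0$.* Apply Proposition 5.3 with $J_\varepsilon=F_0$ and $J_{x,\theta}=F^{\nabla u(x)}_{n(x),\theta}$. Hypothesis 2 holds because $\nabla u\in L^2(\partial\Omega)$. Hypothesis 3 follows from the argument for (5.6), applied to $u$. For hypothesis 1, note that
$$\|F_0^\flat\|^2_{L^2(B_{4K})}\le C\|\nabla u_1\|^2_\infty+C\varepsilon^{1-d}\int_{\partial\Omega\cap B(x,C\varepsilon)}N(\nabla u_2)^2\,dS .$$
The averaging operators on the right are uniformly bounded on $L^1(\partial\Omega)$ and on $L^\infty(\partial\Omega)$. They therefore send a fixed integrable function to a uniformly integrable family.

The proposition gives the boundary integral in $\mathcal B_\varepsilon$. This proves (1.3).

*Strong convergence.* Let $f\in L^2$. By (1.3) and $\chi^\varepsilon P\rightharpoonup0$, we have $z/\varepsilon+W_\varepsilon\rightharpoonup0$ in $L^q$.

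The family $z/\varepsilon$ is bounded in $L^q$, and in $H^1_{\rm loc}(\Omega)$ by (4.7). Since $q>2$, it is precompact in $L^2(\Omega)$.

Taking $g=L_0^*\phi$ with $\phi\in C_c^\infty(\Omega)$ shows that the distribution $L_0W_\varepsilon$ does not depend on $\varepsilon$. Thus $W_\varepsilon-W_1$ is $L_0$-harmonic and bounded in $L^q$. It too is precompact in $L^2(\Omega)$.

Hence $z/\varepsilon+W_\varepsilon\to0$ in $L^2(\Omega)$. Combining this with (4.8) for $\beta=\chi$ proves (1.4). ∎

### Proof of Corollary 4

Let $R_\varepsilon$ and $R_0$ be the self-adjoint inverses on $L^2$, restricted to mean-zero functions in the Neumann case. By Theorem 2, $\|R_\varepsilon-R_0\|\le C\varepsilon$. First-order perturbation theory shows that the eigenvalues of $R_\varepsilon$ near $\lambda^{-1}$ are, up to $O(\varepsilon^2)$, equal to $\lambda^{-1}$ plus the eigenvalues of the symmetric matrix
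$$((R_\varepsilon-R_0)\phi_i,\phi_j)=-\varepsilon\lambda^{-2}\mathcal B_\varepsilon(\phi_i,\phi_j)+o(\varepsilon).$$
Taking reciprocals proves the first assertion.

In the scalar Dirichlet case, $\nabla\phi_1=(\partial_n\phi_1)n$ on $\partial\Omega$. It remains to show that $B(\phi_1,\phi_1)=0$. Put $\chi_k=\chi e_k$ and $b_{jk}=e_j\cdot(AT-\hat A)e_k$. Integration by parts in (2.3) gives
$$c_{jkl}:=\mathsf C_je_k\cdot e_l=\langle\chi_kb_{jl}-\chi_lb_{jk}\rangle,$$
which is antisymmetric in $k,l$. Hence
$$\int\eta_\varepsilon c_{jkl}\,\partial_{jk}\phi_1\,\partial_l\phi_1=-\int c_{jkl}(\partial_l\eta_\varepsilon)(\partial_{jk}\phi_1)\,\phi_1 .$$
By the boundary Poincaré inequality and Lemma 4.1(a), $\|\phi_1\|_{L^2(\Sigma_t)}\le Ct^{3/2}$. So the right side is bounded by $C\|\delta^{1/2}\nabla^2\phi_1\|_{L^2(\Sigma_{2K\varepsilon})}$, which tends to $0$. ∎

### Proof of Theorem 5

Use the Dirichlet versions of $\Psi$, $v$ and $v_\varepsilon$. For $n=n(x)$, define on $\mathbb H_n$
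$$J_{x,\theta}(y)=A_\theta(y)\,\nabla_y\bigl[(1-\eta_n(y))\Phi(x,\theta+y)\bigr].$$
By ellipticity of $\hat A$, there is a unique vector $\bar\Phi(x,\theta)\in\mathbb R^m$ such that
$$\hat A(\bar\Phi(x,\theta)\otimes n)\cdot(a\otimes n)=\mathcal E_n\bigl[J_{x,\theta}\cdot\nabla\Psi^{a\otimes n}_{n,\theta}\bigr]\qquad\text{for all }a\in\mathbb R^m .\tag{6.1}$$
By (5.4), $\bar\Phi$ is bounded, and it is independent of $\theta$ when $n$ is irrational. The solution by transposition is defined by
$$(\bar V_\varepsilon,g)=-\int_{\partial\Omega}\hat A\bigl(\bar\Phi(x,x/\varepsilon)\otimes n\bigr)\cdot\nabla v\,dS .$$
It is $L_0$-harmonic and bounded in $L^q$.

Put $\Phi_\varepsilon=(1-\eta_\varepsilon)\Phi(x,x/\varepsilon)$ and $J_\varepsilon=\varepsilon A^\varepsilon\nabla\Phi_\varepsilon$. Then $\|\Phi_\varepsilon\|_{L^q(\Omega)}\to0$. The field $J_\varepsilon$ is uniformly bounded and vanishes outside $\Sigma_{2K\varepsilon}$. Since $V_\varepsilon-\Phi_\varepsilon\in H^1_0(\Omega)$,
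$$(V_\varepsilon-\Phi_\varepsilon,g)=a_\varepsilon(V_\varepsilon-\Phi_\varepsilon,v_\varepsilon)=-\frac1\varepsilon\int J_\varepsilon\cdot\nabla v_\varepsilon .$$
By (4.4), $V_\varepsilon$ is bounded in $L^q$.

The hypotheses of Proposition 5.3 hold because $J_\varepsilon$ is bounded and $\Phi\in C^1$. On $\partial\Omega$ we have $\nabla v=\partial_nv\otimes n$. So the proposition and (6.1) give $(V_\varepsilon-\bar V_\varepsilon,g)\to0$ for all $g\in C_c^\infty(\Omega)$.

Both families are bounded in $L^q$ and, by Caccioppoli's inequality, in $H^1_{\rm loc}(\Omega)$. The convergence is therefore strong in $L^2(\Omega)$. ∎

## References

1. H. Aleksanyan, *Slow convergence in periodic homogenization problems for divergence type elliptic operators*, arXiv:1509.04104.
2. S. Armstrong, T. Kuusi, J.-C. Mourrat, C. Prange, *Quantitative analysis of boundary layers in periodic homogenization*, Arch. Ration. Mech. Anal. 226 (2017).
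3. S. Armstrong, Z. Shen, *Lipschitz estimates in almost-periodic homogenization*, Comm. Pure Appl. Math. 69 (2016).
4. M. Avellaneda, F.-H. Lin, *Compactness methods in the theory of homogenization*, Comm. Pure Appl. Math. 40 (1987).
5. A. Bensoussan, J.-L. Lions, G. Papanicolaou, *Asymptotic Analysis for Periodic Structures*, North-Holland, 1978.
6. B. Dahlberg, *Poisson semigroups and singular integrals*, Proc. Amer. Math. Soc. 97 (1986).
7. B. Dahlberg, C. Kenig, J. Pipher, G. Verchota, *Area integral estimates for higher order elliptic equations and systems*, Ann. Inst. Fourier 47 (1997).
8. B. Dahlberg, C. Kenig, G. Verchota, *Boundary value problems for the systems of elastostatics in Lipschitz domains*, Duke Math. J. 57 (1988).
9. W. Feldman, *Homogenization of the oscillating Dirichlet boundary condition in general domains*, arXiv:1303.1854.
10. W. Gao, *Layer potentials and boundary value problems for elliptic systems in Lipschitz domains*, J. Funct. Anal. 95 (1991).
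11. D. Gérard-Varet, N. Masmoudi, *Homogenization in polygonal domains*, J. Eur. Math. Soc. 13 (2011); *Homogenization and boundary layers*, Acta Math. 209 (2012).
12. G. Griso, *Interior error estimate for periodic homogenization*, Anal. Appl. 4 (2006); arXiv:1109.1908.
13. C. Kenig, F. Lin, Z. Shen, *Convergence rates in $L^2$ for elliptic homogenization problems*, Arch. Ration. Mech. Anal. 203 (2012).
14. S. Kim, K.-A. Lee, H. Shahgholian, *Homogenization of the boundary value for the Dirichlet problem*, arXiv:1201.6683.
15. S. Moskow, *A cell problem for the boundary density and approximation of boundary correctors in homogenization theory*, arXiv:2610.17026.
16. S. Moskow, M. Vogelius, *First-order corrections to the homogenised eigenvalues of a periodic composite medium. A convergence proof*, Proc. Roy. Soc. Edinburgh A 127 (1997).
17. F. Santosa, M. Vogelius, *First-order corrections to the homogenized eigenvalues of a periodic composite medium*, SIAM J. Appl. Math. 53 (1993).
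18. C. Prange, *Asymptotic analysis of boundary layer correctors in periodic homogenization*, arXiv:1205.1472; *First-order expansion for the Dirichlet eigenvalues of an elliptic system with oscillating coefficients*, arXiv:1111.2517.
19. N. Senik, *Homogenization for piecewise locally periodic problems on a domain*, arXiv:2611.38763.
20. Z. Shen, *Boundary estimates in elliptic homogenization*, Anal. PDE 10 (2017).
21. Z. Shen, *Periodic Homogenization of Elliptic Systems*, Birkhäuser, 2018.
22. Z. Shen, J. Zhuge, *Boundary layers in periodic homogenization of Neumann problems*, Comm. Pure Appl. Math. 71 (2018).
23. T. Suslina, *Homogenization of the Dirichlet problem for elliptic systems: $L_2$-operator error estimates*, Mathematika 59 (2013); *Homogenization of the Neumann problem for elliptic systems with periodic coefficients*, SIAM J. Math. Anal. 45 (2013).
24. Q. Xu, *Convergence rates for general elliptic homogenization problems in a bounded Lipschitz domain*, arXiv:1512.04632.
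25. V. Zhikov, S. Pastukhova, *On operator estimates for some problems in homogenization theory*, Russ. J. Math. Phys. 12 (2005).
26. J. Zhuge, *Uniform boundary regularity in almost-periodic homogenization*, arXiv:1606.04629.
27. J. Zhuge, *Homogenization and boundary layers in domains of finite type*, arXiv:1612.05383.
28. J. Zhuge, *First-order expansions for eigenvalues and eigenfunctions in periodic homogenization*, arXiv:1804.10739.
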